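\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\DeclareMathOperator{\Ho}{Ho}
\DeclareMathOperator{\Sp}{Sp}
\newcommand{\uE}{\underline{E}}
\newcommand{\mQ}{\mathbb Q}
\newcommand{\mR}{\mathbb R}
\newcommand{\mS}{\mathbb S}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\tK}{\widetilde K_0}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rk}[equation]{Remark}
\newtheorem{eg}[equation]{Example}
\newtheorem{con}[equation]{Construction}

\begin{document}

\title{Finiteness obstructions in proper equivariant homotopy theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

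\begin{abstract}
We construct discrete groups whose universal space for proper actions is finitely dominated but has no finite model. More precisely, if a group $\Lambda$ has a finite model, then every element of the reduced projective class group of its proper orbit category is the finiteness obstruction of a group that retracts onto $\Lambda$.

For suitable extensions of a group of type F by a cyclic group of order $23$, the obstruction survives in genuine proper stable homotopy theory: the equivariant sphere spectrum is small, but not finite. For torsion free groups, Serre's question on finitely presented groups of type FP turns out to be equivalent to the vanishing of $\tK(\mZ\Lambda)$ for all groups $\Lambda$ of type F. The same construction disproves the conjecture of Chatterji and Mislin that extends Brown's formula for the complete Euler characteristic.
\end{abstract}

\maketitle

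\section*{Introduction}

This paper compares two finiteness conditions on a discrete group $G$. The first asks for a finite model of the universal space $\uE G$ for proper actions. The second only asks that $\uE G$ be \emph{finitely dominated}, i.e., a retract up to $G$-homotopy of a finite proper $G$-CW-complex. We show that the two conditions are different.

\smallskip

Wall \cite{wall} showed that a finitely dominated connected space has the homotopy type of a finite complex precisely when a class in $\tK(\mZ\pi_1)$ vanishes, and that all classes occur. No \emph{aspherical} space with non-zero obstruction is known. Whether one exists is the finitely presented case of Serre's question whether groups of type FP are of type FL, see \cite{serre} and \cite[Ch.\,VIII]{brown:book}. None is expected, because $\tK(\mZ G)$ is conjectured to vanish when $G$ is torsion free.

For groups with torsion, the equivariant obstruction groups \cite{luck:book} are often non-zero. L\"uck \cite{luck:type} and L\"uck and Meintrup \cite{luck-meintrup} gave algebraic criteria for the finiteness properties of $\uE G$; the step from finite domination to a finite model is governed by this obstruction. Finite models have since been constructed for many groups, for instance for the elementary amenable groups of type FP$_\infty$ \cite{KMN}. Leary and Nucinkis \cite{leary-nucinkis} found finite extensions of groups of type F without a finite model, but in their examples $\uE G$ is not even of finite type. To the best of our knowledge, it has remained open whether the finiteness obstruction of $\uE G$ can ever be non-zero.

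The problem has a stable counterpart. Degrijse, Hausmann, L\"uck, Patchkoria and Schwede \cite{DHLPS} study the homotopy category $\Ho(\Sp_G)$ of genuine proper $G$-spectra, and they observe that a finite model for $\uE G$ makes the sphere spectrum $\mS_G$ a small object. B\'arcenas, Degrijse and Patchkoria \cite{BDP} show that for countable $G$, smallness amounts to the existence of a finite-dimensional stable model and of a stable model of finite type. This stops short of a single finite stable model. Unstable examples do not automatically decide the stable question, because stable cells can be attached along transfers.

For the stable question we use two facts from \cite{DHLPS}: proper homotopy theory is generated by the orbits with finite isotropy, and homomorphisms of groups carry these generators to one another. A projective module over a finite group $K$ defines a retract of a finite wedge of free orbits, and this retract need not be finite. We build a group $G$ containing $K$ for which such a retract is a `cell' of $\mS_G$, and we detect it by induction along a retraction $G\to K$. The group itself is a variant of those of Bestvina and Brady; Remark \ref{rk:earlier} describes the sources of the construction.

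\smallskip

The results are as follows.

$\bullet$ Let $\Lambda$ be any group and $B$ a finite proper $(\Lambda\times\mZ)$-CW-complex. Theorem \ref{thm:cone} provides a group $G=\pi\rtimes\Lambda$ such that $\uE G$ arises from a finite complex by coning off one $G$-orbit of copies of $B$. The stabilizer of such a copy is $\Lambda$; the translation symmetry of $B$ is absent from $G$.

$\bullet$ If $\uE\Lambda$ has a finite model, then every class in the obstruction group of $\Lambda$ is the finiteness obstruction of such a group $G$, see Theorem \ref{thm:realization}. In particular, there is a group $G$ with a subgroup of type F and of index $23$ such that $\uE G$ is finitely dominated and has no finite model.

$\bullet$ This group can be chosen so that $\mS_G$ is small but is not a finite $G$-spectrum, see Theorem \ref{thm:stable}.

$\bullet$ We do not settle Serre's question for torsion free groups. Corollary \ref{cor:serre} shows, however, that its finitely presented case is equivalent to the vanishing of $\tK(\mZ\Lambda)$ for all groups $\Lambda$ of type F.

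$\bullet$ Brown's formula expresses the complete Euler characteristic of a group through Euler characteristics of centralizers. Theorem \ref{thm:brown} shows that it fails in the generality conjectured by Chatterji and Mislin \cite{chatterji-mislin}.

\medskip

{\bf Conventions.} All groups are discrete. A $G$-CW-complex is \emph{proper} if its isotropy groups are finite, and \emph{finite} if it has finitely many orbits of cells. A model for $\uE G$ is a proper $G$-CW-complex whose $H$-fixed points are contractible for every finite subgroup $H$. A group is \emph{of type F} if it has a finite Eilenberg--Mac\,Lane complex. Homotopy pushouts are double mapping cylinders. We freely use the equivariant forms of cellular approximation, the gluing lemma and Whitehead's theorem \cite[Ch.\,I]{luck:book}.

\section{Finite and finitely dominated complexes}

In this section we recall the finiteness obstruction and mapping telescopes, and we record a standard triangulation result. None of this material is new.

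\begin{defn}
A proper $G$-CW-complex $X$ is \emph{homotopy finite} if it is $G$-homotopy equivalent to a finite proper $G$-CW-complex. It is \emph{finitely dominated} if its identity factors up to $G$-homotopy through a finite proper $G$-CW-complex.
\end{defn}

By cellular approximation and the gluing lemma, a homotopy pushout of homotopy finite complexes is homotopy finite.

\begin{con}[Finiteness obstruction]\label{con:obstruction}
We write $\cO_G$ for the category of the $G$-sets $G/H$ with $H$ finite. An \emph{$\cO_G$-module} is a contravariant functor from $\cO_G$ to abelian groups. It is \emph{free} if it is a sum of modules of the form $\mZ[\cO_G(-,G/H)]$. We let $\tK(\cO_G)$ be the Grothendieck group of finitely generated projective $\cO_G$-modules, modulo the classes of the free ones. There is a splitting
\begin{equation}\label{eq:splitting}
 \tK(\cO_G)\ \cong\ \bigoplus_{(H)} \tK(\mZ[N_G H/H])\ ,
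\end{equation}
indexed by the conjugacy classes of finite subgroups \cite[\S 10]{luck:book}.

The cellular chains of the fixed point spaces of a proper $G$-CW-complex $X$ form a complex $\underline C_*(X)$ of free $\cO_G$-modules. If $X$ is finitely dominated, then $\underline C_*(X)$ is chain homotopy equivalent to a bounded complex $P_*$ of finitely generated projective modules, and one sets
\[ o(X)\ =\ \sum_n(-1)^n[P_n]\ \in\ \tK(\cO_G)\ . \]
This class depends only on the chain homotopy type, and it is additive in cofiber sequences of chain complexes \cite[\S 11]{luck:book}. In particular, $o(X)=0$ if $X$ is homotopy finite. For torsion free $G$, the class $o(\uE G)$ is Wall's obstruction of $BG$.

A homomorphism $\alpha:G\to G'$ gives a functor $G'\times_\alpha-:\cO_G\to\cO_{G'}$. Left Kan extension along it preserves finitely generated free modules and takes $\underline C_*(X)$ to $\underline C_*(G'\times_\alpha X)$. So we obtain a homomorphism $\alpha_*:\tK(\cO_G)\to\tK(\cO_{G'})$, functorial in $\alpha$, such that $o(G'\times_\alpha X)=\alpha_*(o(X))$.
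\end{con}

\begin{con}[Telescopes]\label{con:telescope}
Let $f$ be a cellular equivariant self-map of a finite proper $\Lambda$-CW-complex $W$. Its \emph{telescope} is
\[ T(f)\ =\ (W\times[0,1]\times\mZ)\,/\,(w,1,m)\sim(f(w),0,m+1)\ . \]
Translation in the last coordinate makes $T(f)$ a finite proper $(\Lambda\times\mZ)$-CW-complex. For a subgroup $H$ of $\Lambda$ we have $T(f)^H=T(f^H)$. The part of the telescope between two integers deformation retracts onto its right end. So the homotopy and homology groups of $T(f)^H$ are the colimits of those of $W^H$ along iteration of $f^H$.
\end{con}

We write $|\cP|$ for the order complex of a poset $\cP$. This is a flag complex, and an automorphism of $\cP$ that preserves a simplex fixes all of its vertices.

\begin{prop}\label{prop:poset}
Let $\Delta$ be a group. Every finite proper $\Delta$-CW-complex is $\Delta$-homotopy equivalent to $|\cP|$ for a $\Delta$-poset $\cP$ with finite stabilizers and finitely many orbits of chains.
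\end{prop}
\begin{proof}
By induction on the number of equivariant cells, it suffices to treat a complex obtained from such a space $|\cP|$ by attaching $\Delta/H\times D^n$ along a map $S^{n-1}\to|\cP^H|$. We may assume that this map is simplicial for some triangulation of the sphere, with face poset $\cS$. Sending a face to the largest vertex of its image is an order preserving map $\varphi:\cS\to\cP^H$ whose realization is homotopic to the attaching map.

We extend the orders on the two summands of $\cM=\cP\amalg(\Delta/H\times\cS)$ by declaring $(\delta H,s)<x$ whenever $\delta\varphi(s)\leq x$. The retraction $\rho:\cM\to\cP$ given by $\rho(\delta H,s)=\delta\varphi(s)$ satisfies $y\leq\rho(y)$ for all $y$, so it realizes to a $\Delta$-homotopy equivalence. For every coset $\delta H$ we now adjoin to $\cM$ one element that lies above exactly the elements of $\{\delta H\}\times\cS$. On order complexes, this attaches the desired cell. The new stabilizers are finite. Since $|\cP|$ is proper and finite, it is locally finite; so only finitely many orbits of chains have been added.
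\end{proof}

\section{Coning off a periodic complex}

This section contains the group theoretic construction on which all our results rest. We define the group in Construction \ref{con:group} and describe its universal space in Theorem \ref{thm:cone}.

\begin{con}\label{con:group}
Let $\Lambda$ be a group. We set $\Delta=\Lambda\times\mZ$ and write $t$ for the generator of $\mZ$. Given a finite proper $\Delta$-CW-complex $B$, we choose an order complex $L$ that is $\Delta$-homotopy equivalent to $B$, as in Proposition \ref{prop:poset}.

We let $A$ be the right-angled Artin group of $L$. It is generated by the vertices of $L$, subject to the relations that adjacent vertices commute. The vertices of a simplex $\sigma$ form a basis of a free abelian subgroup $A_\sigma$. We allow the empty simplex, with $A_\emptyset=\{1\}$. The action of $\Delta$ on $L$ gives a semidirect product $\Gamma=A\rtimes\Delta$. We define a homomorphism $\chi:\Gamma\to\mZ$ by
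\[ \chi(v)=1\ \text{ for all vertices $v$ of $L$}\ ,\qquad \chi(t)=1\ ,\qquad \chi(\Lambda)=0\ , \]
and we set
\[ G\ =\ \ker(\chi)\ . \]
The group $G$ contains $\Lambda$, and the projection $\Gamma\to\Lambda$ restricts to a retraction $\alpha:G\to\Lambda$. The kernel $\pi$ of $\alpha$ lies in $A\rtimes\mZ$, so it is torsion free. Thus $G=\pi\rtimes\Lambda$.

Finally, we let $D$ be the order complex of the poset of all cosets $aA_\sigma$, ordered by inclusion. The group $\Gamma$ acts on this poset by
\[ (a\delta)\cdot bA_\sigma\ =\ a\,\delta(b)\,A_{\delta\sigma}\ , \]
for $a,b\in A$ and $\delta\in\Delta$. This makes $D$ a $\Gamma$-CW-complex.
\end{con}

\begin{prop}\label{prop:fixed}
The space $D^H$ is contractible for every finite subgroup $H$ of $\Gamma$.
\end{prop}
\begin{proof}
For a finite full subcomplex $L'$ of $L$, the Artin group $A'$ of $L'$ is a retract of $A$. So its coset complex $D(L')$ is a subcomplex of $D$. The complex $D(L')$ is the modified Deligne complex of $A'$. By a theorem of Charney and Davis \cite[Thm.\,4.3.5]{charney-davis}, it is a finite-dimensional CAT(0) cube complex, whose cubes are the intervals of the poset. In particular, automorphisms of the poset act by isometries.

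We let $\bar H$ be the image of $H$ in $\Delta$. We consider those finite full subcomplexes $L'$ that are $\bar H$-invariant and so large that $H\leq A'\rtimes\bar H$. The complexes $D(L')$ then form a directed system of $H$-invariant subcomplexes with union $D$. A finite group of isometries of a complete CAT(0) space has a non-empty convex fixed set \cite[II.2.8]{bridson-haefliger}. The metric and the weak topology give the same homotopy type, so each subcomplex $D(L')^H$ is contractible. Hence so is their directed union $D^H$.
\end{proof}

\begin{thm}\label{thm:cone}
Let $\Lambda$ be a group, $B$ a finite proper $(\Lambda\times\mZ)$-CW-complex, and $G=\pi\rtimes\Lambda$ the group of Construction \ref{con:group}. There is a finite proper $G$-CW-complex $Y$ and a diagram of $G$-maps
\begin{equation}\label{eq:pushout}
 Y\ \longleftarrow\ G\times_\Lambda B\ \longrightarrow\ G\times_\Lambda\uE\Lambda
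\end{equation}
whose homotopy pushout is a model for $\uE G$. The right map is induced by a $\Lambda$-map $B\to\uE\Lambda$.
\end{thm}
\begin{proof}
We let $D_0$ be the subcomplex of $D$ spanned by the cosets $aA_\sigma$ with $\sigma\ne\emptyset$. In a first step we show that $D_0$ has finitely many $G$-orbits of simplices. Every simplex of $D_0$ is an $A$-translate of a chain
\[ c\ =\ (A_{\sigma_0}\subset\dots\subset A_{\sigma_k})\qquad\text{with}\qquad \emptyset\ne\sigma_0\subset\dots\subset\sigma_k\ . \]
Since $L$ is a finite $\Delta$-complex, there are finitely many $\Gamma$-orbits. The stabilizer $F$ of $\sigma_k$ in $\Delta$ is finite and fixes $\sigma_k$ pointwise, so the stabilizer of $c$ in $\Gamma$ is $\Gamma_c=A_{\sigma_0}\times F$. Because $\sigma_0$ is non-empty, $\chi$ maps $\Gamma_c$ onto $\mZ$. Hence $\Gamma=G\cdot\Gamma_c$, and the $\Gamma$-orbit of $c$ is a single $G$-orbit. This proves the claim. Moreover,
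\begin{equation}\label{eq:stabilizer}
 G_c\ =\ (A_{\sigma_0}\cap G)\times F\ \cong\ \mZ^r\times F\ ,\qquad r=\dim(\sigma_0)\ .
\end{equation}

Next we describe the rest of $D$. The vertices outside of $D_0$ are the one-element cosets. They are pairwise incomparable, so every simplex outside of $D_0$ contains exactly one of them. The group $\Gamma$ permutes these vertices transitively, and the stabilizer of $\{1\}$ is $\Delta$. Because $\chi(t)=1$, the subgroup $G$ is also transitive on them, with stabilizer $G\cap\Delta=\Lambda$. The cosets that strictly contain $\{1\}$ are the groups $A_\sigma$ for $\sigma\neq\emptyset$. So the link of $\{1\}$ is $\Lambda$-equivariantly the barycentric subdivision of $L$. Writing $CL$ for the cone on $L$, we conclude that
\[ D\ =\ D_0\ \cup_{G\times_\Lambda L}\ (G\times_\Lambda CL)\ . \]

Now we take the product with $\uE G$, with the diagonal action. By Proposition \ref{prop:fixed}, the space $D\times\uE G$ is a model for $\uE G$. It is the pushout of
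\[ D_0\times\uE G\ \longleftarrow\ G\times_\Lambda(L\times\uE G)\ \longrightarrow\ G\times_\Lambda(CL\times\uE G)\ , \]
where the right map is the inclusion of a subcomplex. The restriction of $\uE G$ to any subgroup is a universal proper space for that subgroup. Hence $CL\times\uE G$ is a model for $\uE\Lambda$. Since $L$ is proper, $L\times\uE G$ is $\Lambda$-homotopy equivalent to $L$, and thus to $B$.

By the gluing lemma it remains to show that $D_0\times\uE G$ is homotopy finite. By the first step, this space is built by finitely many attachments of $G/G_c\times\uE G\times D^k$ along $G/G_c\times\uE G\times S^{k-1}$. By \eqref{eq:stabilizer}, the space $\mR^r$ is a finite model for $\uE G_c$. So
\[ G/G_c\times\uE G\ \cong\ G\times_{G_c}\uE G\ \simeq\ G\times_{G_c}\mR^r \]
is homotopy finite. Induction over the attachments finishes the proof.
\end{proof}

\begin{rk}[Relation to earlier constructions]\label{rk:earlier}
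The group $A\cap G$ is the Bestvina--Brady group \cite{bestvina-brady} of the infinite complex $L$. Leary and Nucinkis \cite{leary-nucinkis} extend such groups, for finite $L$, by finite symmetry groups of $L$; Leary and Petrosyan \cite{leary-petrosyan} do the same for Coxeter groups. Coset complexes were used to study characters of right-angled Artin groups by Meier, Meinert and VanWyk \cite{MMV}. The group $\Gamma$ is a graph-wreath product in the sense of Kropholler and Martino \cite{kropholler-martino}.

The additional ingredient here is the choice $\chi(t)=1$. A Bestvina--Brady group has infinitely many orbits of cone points in $D$, so any reduced homology of $L$ is counted infinitely often. The group $\Gamma$ has one orbit, but its stabilizer acts cocompactly on $L$. The group $G$ has one orbit \emph{and} loses the translation $t$ from the stabilizer.
\end{rk}

\section{Realization of finiteness obstructions}

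In this section we apply Theorem \ref{thm:cone} to the telescope of a homotopy idempotent. The use of such telescopes goes back to Wall \cite{wall} and Mather \cite{mather}. Theorem \ref{thm:realization} is our main result, and its two corollaries treat finite and torsion free groups $\Lambda$.

\begin{thm}\label{thm:realization}
Let $\Lambda$ be a group with a finite model for $\uE\Lambda$, and let $\xi\in\tK(\cO_\Lambda)$. There is a group $G=\pi\rtimes\Lambda$, with $\pi$ torsion free, that has the following properties.
\begin{enumerate}[\em (i)]
\item The space $\uE G$ is finitely dominated.
\item We have $o(\uE G)=i_*(\xi)$, where $i:\Lambda\to G$ is the inclusion. If $\xi\ne0$, then $\uE G$ has no finite model.
\item If $\Lambda$ is finite, then $\pi$ is of type F.
\end{enumerate}
\end{thm}
\begin{proof}
We write $\xi=-[P]$, where $P$ is the image of an idempotent endomorphism $e$ of a free module
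\[ M\ =\ \bigoplus_{j=1}^k\ \mZ[\cO_\Lambda(-,\Lambda/H_j)]\ . \]
We let $b_j\in M(\Lambda/H_j)$ be the generator of the $j$-th summand. We choose a finite model $E$ for $\uE\Lambda$ and $0$-cells $x_j\in E^{H_j}$. We form $W$ from $E$ by attaching cells $\Lambda/H_j\times D^2$ along the constant maps to the points $x_j$.

For every finite subgroup $H$ of $\Lambda$, the space $W^H$ consists of the contractible space $E^H$ and one $2$-sphere for each element of $\coprod_j(\Lambda/H_j)^H$. So $W^H$ is simply connected, its reduced homology is concentrated in degree $2$, and
\[ \pi_2(W^H)\ \cong\ H_2(W^H)\ \cong\ M(\Lambda/H)\ , \]
naturally in $\Lambda/H$. We define a cellular $\Lambda$-map $f:W\to W$ as the identity on $E$, and on the $j$-th sphere as a based map $S^2\to W^{H_j}$ that represents $e(b_j)$. Then $f$ induces $e$ on $M$. Since $e^2=e$, the maps $f$ and $f\circ f$ are $\Lambda$-homotopic relative to $E$.

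We set $B=T(f)$. By Construction \ref{con:telescope}, every space $B^H$ is simply connected, and its reduced homology is $P(\Lambda/H)$ in degree $2$, naturally in $\Lambda/H$. We let $G$ and $Y$ be as in Theorem \ref{thm:cone}, and we write $X$ for the homotopy pushout of \eqref{eq:pushout}, with $\uE\Lambda=E$.

(i) We let $u:W\to B$ be the inclusion of the copy of $W$ at level $0$. We define a $\Lambda$-map $r:B\to W$ by $f$ on every copy of $W$, and by a homotopy from $f$ to $f\circ f$ on every cylinder. A class in $H_2(B^H)$ is represented by some $x\in M(\Lambda/H)$ at some level, and $u\circ r$ takes it to the class of $e(x)$ at level $0$. Both classes are represented by $e(x)$ at all sufficiently high levels, so they agree. Hence $u\circ r$ is a homology isomorphism on all fixed point spaces. These spaces are simply connected, so $u\circ r$ is a $\Lambda$-homotopy equivalence.

We precompose both maps in \eqref{eq:pushout} with $G\times_\Lambda u$ and call the new homotopy pushout $X'$. It is homotopy finite because $Y$, $W$ and $E$ are finite. Precomposition with $G\times_\Lambda(u\circ r)$ gives a third homotopy pushout $X''$. The maps $r$ and $u$ induce $G$-maps
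\[ X''\ \longrightarrow\ X'\ \longrightarrow\ X\ , \]
and their composite is a $G$-homotopy equivalence by the gluing lemma. So $X$ is finitely dominated.

(ii) The mapping cone of $\underline C_*(B)\to\underline C_*(E)$ is a bounded complex of free $\cO_\Lambda$-modules, and its only homology is the projective module $P$ in degree $3$. So it is chain homotopy equivalent to $P$ in degree $3$. Its induction along $i$ is the relative chain complex of the pair $(X,Y)$. Since $Y$ is finite, we obtain
\[ o(X)\ =\ o(Y)-i_*[P]\ =\ i_*(\xi)\ . \]
The retraction $\alpha:G\to\Lambda$ satisfies $\alpha_*(i_*(\xi))=\xi$. So $o(X)$ is non-zero whenever $\xi$ is.

(iii) If $\Lambda$ is finite, then $P(\Lambda/1)$ is a finitely generated free abelian group. So $B$ is non-equivariantly homotopy equivalent to a finite wedge of $2$-spheres. Restricted to $\pi$, the diagram \eqref{eq:pushout} becomes $Y\leftarrow\pi\times B\to\pi\times E$. Since $\pi$ is torsion free and of finite index in $G$, all three terms are homotopy finite free $\pi$-complexes. So the same holds for the contractible complex $X$.
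\end{proof}

\begin{cor}\label{cor:finite}
Let $K$ be a finite group with $\tK(\mZ K)\neq0$. There is a group $G=\pi\rtimes K$, with $\pi$ of type F, such that $\uE G$ is finitely dominated and has no finite model.
\end{cor}
\begin{proof}
A point is a model for $\uE K$, and $\tK(\mZ K)$ is a summand of $\tK(\cO_K)$ by \eqref{eq:splitting}. So Theorem \ref{thm:realization} applies.
\end{proof}

\begin{eg}\label{eg:rim}
Let $p$ be a prime and $\zeta$ a primitive $p$-th root of unity. By Rim's theorem \cite{rim}, extension of scalars is an isomorphism from $\tK(\mZ C_p)$ to the ideal class group $\tK(\mZ[\zeta])$. For $p=23$ this group has order $3$, see \cite{washington}. So the corollary applies to $K=C_{23}$.
\end{eg}

\begin{rk}\label{rk:mather}
If $\uE G$ is finitely dominated, then $\uE(G\times\mZ)$ has a finite model; this is Mather's trick \cite{mather}. Indeed, suppose that the finite proper complex $Z$ dominates $\uE G$, and let $g$ be a cellular approximation of the composite $Z\to\uE G\to Z$. For finite $H\leq G$ the space $Z^H$ is non-empty and $g^H$ is null-homotopic, so $T(g)^H$ is contractible. Hence $T(g)$ is a finite model for $\uE(G\times\mZ)$. Corollary \ref{cor:finite} thus shows that the existence of a finite model does not pass to direct factors.
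\end{rk}

In the next corollary, the implication from (b) to (a) is classical.

\begin{cor}\label{cor:serre}
The following statements are equivalent.
\begin{enumerate}[\em (a)]
\item Every group $G$ for which $BG$ is finitely dominated is of type F.
\item The group $\tK(\mZ\Lambda)$ is trivial for every group $\Lambda$ of type F.
\end{enumerate}
\end{cor}
\begin{proof}
Suppose that $\Lambda$ is of type F and $\xi\in\tK(\mZ\Lambda)$ is non-zero. The group $G$ of Theorem \ref{thm:realization} is then torsion free, and it violates (a).

Conversely, we assume (b) and let $BG$ be finitely dominated. Then $G$ is torsion free, and $G\times\mZ$ is of type F by Remark \ref{rk:mather}. So $\tK(\mZ G)$ is a retract of the trivial group $\tK(\mZ[G\times\mZ])$. Hence $G$ is of type F by Wall's theorem \cite{wall}.
\end{proof}

\section{Small versus finite sphere spectra}

In this section we show that the obstruction can survive stabilization. We use the following facts from \cite{DHLPS}. The category $\Ho(\Sp_G)$ is triangulated, and the spectra $\Sigma^\infty_+G/H$ for finite $H$ form a set of small generators \cite[Cor.\,1.3.11]{DHLPS}. Suspension spectra of proper $G$-CW-complexes are cofibrant, and $\mS_G\cong\Sigma^\infty_+\uE G$. If a homomorphism $\alpha:G\to K$ is injective on finite subgroups, then $K\ltimes_\alpha-:\Sp_G\to\Sp_K$ is a left Quillen functor for the stable model structures \cite[Thm.\,1.4.1]{DHLPS}. So it has an exact left derived functor $K\ltimes^L_\alpha-$.

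\begin{defn}
An object of $\Ho(\Sp_G)$ is \emph{finite} if it lies in the smallest full subcategory that contains $\Sigma^\infty_+G/H$ for all finite subgroups $H$ and is closed under isomorphisms, shifts in both directions, and cones.
\end{defn}

Closure under retracts is not part of this definition. If $G$ has a finite stable model for $\uE G$ in the sense of \cite{BDP}, then $\mS_G$ is finite.

\begin{thm}\label{thm:stable}
Let $p$ be a prime such that $\mZ[\zeta]$ has non-trivial ideal class group, for example $p=23$. There is a group $G=\pi\rtimes C_p$, with $\pi$ of type F and $\uE G$ finitely dominated, such that $\mS_G$ is small but not finite in $\Ho(\Sp_G)$.
\end{thm}
\begin{proof}
We set $K=C_p$ and $R=\mZ[\zeta,1/p]$. The ring $R$ is a direct factor of $\mZ[1/p][K]$, so it is flat over $\mZ K$. It is a Dedekind domain, so every finitely generated $R$-module has a class in $\tK(R)$, and this class is additive in exact sequences. The only prime of $\mZ[\zeta]$ above $p$ is the principal ideal $(1-\zeta)$. So inverting $p$ does not change the class group.

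By Example \ref{eg:rim} there is thus a finitely generated projective $\mZ K$-module $Q$ such that $[R\otimes_{\mZ K}Q]\neq0$ in $\tK(R)$. We write $Q$ as the image of an idempotent endomorphism of $(\mZ K)^k$. We carry out the construction in the proof of Theorem \ref{thm:realization} for this idempotent, with all $H_j$ trivial and with $E$ a point. This gives $B$, $G$ and $Y$, and the reduced homology of $B$ is $Q$ in degree $2$. Since $\uE G$ is finitely dominated, $\mS_G$ is a retract of a finite object, and hence small.

The retraction $\alpha:G\to K$ has torsion free kernel, so it is injective on finite subgroups. For an orthogonal $G$-spectrum $Z$ we set
\[ h_n(Z)\ =\ R\otimes_{\mZ K}H_n(K\ltimes^L_\alpha Z;\,\mZ)\ . \]
Here $H_n$ is the homology of the underlying non-equivariant spectrum, with the induced $K$-action. By flatness, $h_*$ takes distinguished triangles to long exact sequences of $R$-modules. For a proper $G$-CW-complex $U$ we have
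\begin{equation}\label{eq:h}
 h_n(\Sigma^\infty_+U)\ \cong\ R\otimes_{\mZ K}H_n(\pi\backslash U;\,\mZ)\ .
\end{equation}

We let $\cT$ be the class of those $Z$ for which $\bigoplus_n h_n(Z)$ is finitely generated and $\sum_n(-1)^n[h_n(Z)]=0$ in $\tK(R)$. This class is closed under isomorphisms, shifts and cones. By \eqref{eq:h}, the homology $h_*(\Sigma^\infty_+G/H)$ is a copy of $R$ if $H$ is trivial, and it is $R/(1-\zeta)=0$ for every other finite subgroup $H$. So $\cT$ contains all finite objects.

Theorem \ref{thm:cone} provides a distinguished triangle
\[ \Sigma^\infty_+(G\times_K B)\ \longrightarrow\ \Sigma^\infty_+Y\vee\Sigma^\infty_+G/K\ \longrightarrow\ \mS_G\ \longrightarrow\ \Sigma^\infty_+(G\times_K B)[1] \]
whose second term is finite. By \eqref{eq:h}, the homology of the first term is $R\otimes_{\mZ K}Q$, concentrated in degree $2$. So the first term does not belong to $\cT$. Hence $\mS_G$ does not belong to $\cT$ either, and it is not finite.
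\end{proof}

\section{Complete Euler characteristics}

In this final section we apply Theorem \ref{thm:cone} to a telescope that is not finitely dominated, but whose fixed point spaces have finite-dimensional rational homology. The result is a counterexample to a conjectured Lefschetz formula for groups.

Let $N$ be a finitely generated projective $\mQ G$-module, given by an idempotent matrix. For $s\in G$, the \emph{Hattori--Stallings rank} $r_N(s)$ is the sum of the coefficients of all conjugates of $s$ in the trace of this matrix. The group $G$ is \emph{of type FP over $\mQ$} if $\mQ$ has a resolution $N_*$ of finite length by finitely generated projective $\mQ G$-modules. In this case its \emph{complete Euler characteristic} and its \emph{Euler characteristic} are
\[ E(G)(s)\ =\ \sum_n(-1)^n\,r_{N_n}(s)\qquad\text{and}\qquad e(G)\ =\ E(G)(1)\ . \]
Such a group has finite $L^2$-Betti numbers, and $e(G)$ is its $L^2$-Euler characteristic $\chi^{(2)}(G)$.

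Brown \cite{brown:euler} proposed the formula $E(G)(s)=e(C_G(s))$ for elements $s$ of finite order, under suitable finiteness conditions. He proved it in many cases, including groups with a finite model for $\uE G$. Chatterji and Mislin \cite[Conj.\,1]{chatterji-mislin} conjecture that
\[ E(G)(s)\ =\ \chi^{(2)}(C_G(s)) \]
whenever $G$ is of type FP over $\mathbb C$ and the centralizers of all elements of finite order have finite $L^2$-Betti numbers. The group in the next theorem satisfies these hypotheses. The telescope in the proof is of the kind introduced by Conner and Floyd \cite{conner-floyd}.

\begin{thm}\label{thm:brown}
There is a group $G=\pi\rtimes C_2$ with the following properties.
\begin{enumerate}[\em (i)]
\item The group $\pi$ is of type F, and $G$ is of type FP over $\mQ$.
\item The centralizer of every element of finite order is of type FP over $\mQ$.
\item The generator $s$ of $C_2$ satisfies $e(C_G(s))=E(G)(s)+1/2$.
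\end{enumerate}
\end{thm}
\begin{proof}
We let $K=C_2$ act on $S^2$ by reflection. We use the $K$-CW-structure with one $0$-cell and one $1$-cell $c$ on the equator, and with $2$-cells $d$ and $sd$, so that $\partial d=\partial(sd)=c$. We choose a cellular self-map of degree $2$ of the equator. The Hurewicz map $\pi_2(S^2,S^1)\to H_2(S^2,S^1)$ is surjective, so we can extend this map over the cell $d$ in such a way that $d$ is sent to the cellular chain $d+sd$. We extend equivariantly to a $K$-map $f:S^2\to S^2$.

The map $f$ annihilates the fundamental class $d-sd$. So the telescope $B=T(f)$ is contractible, while the reduced homology of $B^K$ is $\mZ[1/2]$ in degree $1$. We let $G$ and $Y$ be as in Theorem \ref{thm:cone}. Then the homotopy pushout $X$ of $Y\leftarrow G\times_KB\to G/K$ is a model for $\uE G$.

(i) Since $B$ is contractible, the inclusion $Y\to X$ is a non-equivariant homotopy equivalence. So $Y$ is contractible. Hence $\pi\backslash Y$ is a finite Eilenberg--Mac\,Lane complex, and $C_*(Y;\mQ)$ is a finite resolution of $\mQ$ by finitely generated projective $\mQ G$-modules.

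(ii) Every non-trivial finite subgroup of $G$ has order $2$. We let $z$ be an involution, with centralizer $C$. For a finite subgroup $H$, the $C$-set $(G/H)^z$ is isomorphic to $C/\langle z\rangle$ if $H$ is conjugate to $\langle z\rangle$, and it is empty otherwise. So $C_*(Y^z;\mQ)$ is a bounded complex of finitely generated projective $\mQ C$-modules.

If $z$ is not conjugate to $s$, then $Y^z=X^z$ is contractible, and $C$ is of type FP over $\mQ$. Otherwise we may assume that $z=s$. The contractible space $X^s$ is then the homotopy pushout of
\[ Y^s\ \longleftarrow\ C\times_KB^K\ \longrightarrow\ C/K\ . \]
So $H_*(X^s,Y^s;\mQ)$ is the projective module $\mQ[C/K]$, concentrated in degree $2$. We obtain a distinguished triangle
\begin{equation}\label{eq:triangle}
 C_*(Y^s;\mQ)\ \longrightarrow\ \mQ\ \longrightarrow\ \mQ[C/K][2]\ \longrightarrow\ C_*(Y^s;\mQ)[1]
\end{equation}
in the derived category of $\mQ C$. Thus $\mQ$ is quasi-isomorphic to a bounded complex of finitely generated projective modules, i.e., $C$ is of type FP over $\mQ$.

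(iii) We let $m_n$ be the number of $G$-orbits of $n$-cells of $Y$ whose isotropy groups are conjugate to $K$, and we set $m=\sum_n(-1)^nm_n$. The module $\mQ[G/H]$ is given by the idempotent $|H|^{-1}\sum_{h\in H}h$. So its rank at $s$ is $1/2$ if $H$ is conjugate to $K$, and $0$ otherwise. The resolution in part (i) thus shows that $E(G)(s)=m/2$.

On the other hand, $C_n(Y^s;\mQ)$ is a sum of $m_n$ copies of $\mQ[C/K]$, and this module has rank $1/2$ at the identity. The triangle \eqref{eq:triangle} then gives $e(C_G(s))=m/2+1/2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDP} N.~B\'arcenas, D.~Degrijse, I.~Patchkoria, \emph{Stable finiteness properties of infinite discrete groups.} J. Topol. 10 (2017), 1169--1196.

\bibitem{bestvina-brady} M.~Bestvina, N.~Brady, \emph{Morse theory and finiteness properties of groups.} Invent. Math. 129 (1997), 445--470.

\bibitem{bridson-haefliger} M.~R.~Bridson, A.~Haefliger, \emph{Metric spaces of non-positive curvature.} Grundlehren Math. Wiss. 319, Springer, 1999.

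\bibitem{brown:book} K.~S.~Brown, \emph{Cohomology of groups.} Graduate Texts in Math. 87, Springer, 1982.

\bibitem{brown:euler} K.~S.~Brown, \emph{Complete Euler characteristics and fixed-point theory.} J. Pure Appl. Algebra 24 (1982), 103--121.

\bibitem{charney-davis} R.~Charney, M.~W.~Davis, \emph{The $K(\pi,1)$-problem for hyperplane complements associated to infinite reflection groups.} J. Amer. Math. Soc. 8 (1995), 597--627.

\bibitem{chatterji-mislin} I.~Chatterji, G.~Mislin, \emph{Hattori--Stallings trace and Euler characteristics for groups.} In: Geometric and cohomological methods in group theory, London Math. Soc. Lecture Note Ser. 358, Cambridge Univ. Press, 2009.

\bibitem{conner-floyd} P.~E.~Conner, E.~E.~Floyd, \emph{On the construction of periodic maps without fixed points.} Proc. Amer. Math. Soc. 10 (1959), 354--360.

\bibitem{DHLPS} D.~Degrijse, M.~Hausmann, W.~L\"uck, I.~Patchkoria, S.~Schwede, \emph{Proper equivariant stable homotopy theory.} Mem. Amer. Math. Soc. 288 (2023).

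\bibitem{KMN} P.~H.~Kropholler, C.~Mart\'inez-P\'erez, B.~E.~A.~Nucinkis, \emph{Cohomological finiteness conditions for elementary amenable groups.} J. Reine Angew. Math. 637 (2009), 49--62.

\bibitem{kropholler-martino} P.~H.~Kropholler, A.~Martino, \emph{Graph-wreath products and finiteness conditions.} J. Pure Appl. Algebra 220 (2016), 422--434.

\bibitem{leary-nucinkis} I.~J.~Leary, B.~E.~A.~Nucinkis, \emph{Some groups of type VF.} Invent. Math. 151 (2003), 135--165.

\bibitem{leary-petrosyan} I.~J.~Leary, N.~Petrosyan, \emph{On dimensions of groups with cocompact classifying spaces for proper actions.} Adv. Math. 311 (2017), 730--747.

\bibitem{luck:book} W.~L\"uck, \emph{Transformation groups and algebraic K-theory.} Lecture Notes in Math. 1408, Springer, 1989.

\bibitem{luck:type} W.~L\"uck, \emph{The type of the classifying space for a family of subgroups.} J. Pure Appl. Algebra 149 (2000), 177--203.

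\bibitem{luck-meintrup} W.~L\"uck, D.~Meintrup, \emph{On the universal space for group actions with compact isotropy.} In: Geometry and topology: Aarhus (1998), Contemp. Math. 258, Amer. Math. Soc., 2000, 293--305.

\bibitem{mather} M.~Mather, \emph{Counting homotopy types of manifolds.} Topology 4 (1965), 93--94.

\bibitem{MMV} J.~Meier, H.~Meinert, L.~VanWyk, \emph{Higher generation subgroup sets and the $\Sigma$-invariants of graph groups.} Comment. Math. Helv. 73 (1998), 22--44.

\bibitem{rim} D.~S.~Rim, \emph{Modules over finite groups.} Ann. of Math. (2) 69 (1959), 700--712.

\bibitem{serre} J.-P.~Serre, \emph{Cohomologie des groupes discrets.} In: Prospects in mathematics, Ann. of Math. Studies 70, Princeton Univ. Press, 1971, 77--169.

\bibitem{wall} C.~T.~C.~Wall, \emph{Finiteness conditions for CW-complexes.} Ann. of Math. (2) 81 (1965), 56--69.

\bibitem{washington} L.~C.~Washington, \emph{Introduction to cyclotomic fields.} Second edition, Graduate Texts in Math. 83, Springer, 1997.

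\end{thebibliography}

\end{document}
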